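# Rigidity of the Yang–Mills Measure on Compact Surfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the two-dimensional Yang–Mills measure is determined by its symmetry. We consider random holonomies on a closed oriented surface which are continuous in probability and whose law is invariant under area-preserving diffeomorphisms. No action, independence or Markov property is assumed. If the structure group is simple and the holonomy is irreducible and has no point vortices, then its law is a mixture of Yang–Mills measures and flat connections.

This follows from a classification valid for every compact connected group and every genus. The ergodic invariant laws whose local holonomy group is the whole structure group are described by coupling constants, a topological type and a square-summable family of vortices. The proof turns the symmetry into an invariance under braids, upgrades it to an invariance under twist flows, and passes to the limit of small scales.

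## Introduction

Following Driver [Dr] and Sengupta [Se], Lévy constructed the Yang–Mills measure as a random holonomy with four properties [L1, Theorem 2.9.1]. Its law on each graph is given by a product of heat kernels; it is continuous in probability; it is multiplicative; and it is invariant under area-preserving diffeomorphisms. The last three are natural requirements for any random connection built from an area form alone. The first is imported from physics, and Lévy observes that the choice of the heat kernel may look arbitrary [L1, §§1.4, 1.6]. We show that, degenerate cases and point vortices aside, the last three properties imply the first.

### Statement of the problem.

Let $M$ be a closed connected oriented surface of genus $g$, with an area form $\sigma$ of total mass $1$. Let $G$ be a compact connected Lie group with a bi-invariant metric, and set $|x|=d(1,x)$. A path is a finite concatenation of smooth embedded arcs. The distance $d_1$ between two paths is their uniform distance plus the absolute difference of their lengths.

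A *holonomy field* is a family $(H_c)$ of $G$-valued random variables indexed by paths, such that:

- $H_{c^{-1}}=H_c^{-1}$ and $H_{cc'}=H_cH_{c'}$ almost surely;
- $H_{c_n}\to H_c$ in probability when $c_n\to c$ for $d_1$ with fixed end points.

By its *law* we mean the distributions, up to simultaneous conjugation, of the tuples $(H_{l_1},\dots,H_{l_k})$, where the $l_i$ are loops with a common base point. The field is *invariant* if $(H_{\varphi(c)})$ has the law of $(H_c)$ for every area-preserving diffeomorphism $\varphi$ isotopic to the identity. It is *ergodic* if its law is an extreme point of the set of invariant laws. The problem is to find the invariant fields.

For a connected open set $D\ni m$, let $\mathrm{Hol}_m(D)$ be the closed group generated by the $H_l$, where $l$ runs over a countable dense set of loops in $D$ based at $m$. Up to null sets it does not depend on the set chosen. The *local holonomy group* $K_m$ is the intersection of these groups over the balls centred at $m$. Decreasing sequences of closed subgroups stabilize, so $K_m$ is the group of every sufficiently small ball.

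The field is *irreducible* if $\mathrm{Hol}_m(M)=G$ almost surely, and *full* if $K_m=G$ almost surely. It is *flat* if $H_l=1$ almost surely for each contractible loop.

Finally, cut $M$ by a graph into $n$ discs $F$ of area $1/n$ and let $n\to\infty$. The field *has no vortices* if $\max_F|H_{\partial F}|\to0$ in probability. A bound $E|H_{\partial F}|^4\le \mathrm{const}\cdot\sigma(F)^2$ is sufficient for this. The field is of *finite type* if the number of faces with $H_{\partial F}\ne1$ is tight. For invariant fields, these notions depend neither on $m$ nor on the graphs (Section 2).

### Results.

**Theorem A.** *Suppose that the Lie algebra of $G$ is simple. The law of an irreducible invariant field without vortices is a convex combination of the law of a flat field and a mixture of Yang–Mills measures. The mixture is over the coupling constant and the isomorphism class of the bundle.*

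To remove the assumptions on the group and on the vortices, recall that $G$ has a finite cover $A\times S$, with $A$ a torus and $S$ simply connected. In Section 1 we construct, for this cover, explicit measures $\mu_\theta$, called *Yang–Mills measures with vortices*.

**Theorem B.** *For every compact connected $G$, the laws of the full invariant fields are exactly the mixtures of the images of the measures $\mu_\theta$. If $G=A\times S$, the mixing measure is unique, and the $\mu_\theta$ are exactly the full ergodic laws.*

**Theorem C.** *An ergodic invariant field satisfies one of the following.*

1. *Its holonomy group is almost surely a proper subgroup of $G$.*
2. *Its image in $G/K$ is of finite type, for some proper closed normal subgroup $K$.*
3. *Its law is the image of a measure $\mu_\theta$.*

We do not classify the first two cases further. In the first the structure group reduces. The second leads to the finite-dimensional dynamics of braid groups on character varieties, for which see [CDM].

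### Earlier work.

Holonomy fields built from other convolution semigroups go back to Albeverio, Høegh-Krohn and Holden [AHH]. Lévy [L3] axiomatized Markovian holonomy fields, which are families of measures on all surfaces compatible with cutting and gluing, and attached a Lévy process to each regular one. Gabriel [Ga] classified their planar analogues and computed the spherical part of the general ones. The universality theorems of Dang and Nohra [DN] and of Lemoine and Nohra [LN] identify the limits of lattice measures which are products over plaquettes. All these characterizations assume some independence. Here a single measure on a single surface is given, and the product over faces is a conclusion.

The closest results are of de Finetti type. Gabriel introduced braid invariance into the subject and proved a de Finetti theorem for infinite braid-invariant sequences; see also Gohm and Köstler [GK]. Infinite sequences correspond to infinite area. The commutative model for finite area is Kallenberg's description of processes with exchangeable increments on $[0,1]$ [Ka]. Theorem B is a non-Abelian counterpart of it.

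### The method.

Section 2 encodes an invariant field by a process on $[0,1]$ with braid-invariant increments. Section 3 shows that, given the conjugacy classes of $n$ small faces, the holonomy follows a Liouville measure outside an event of small probability. The passage from Dehn twists to flows is borrowed from the ergodicity theorems of Goldman [Go2] and Pickrell and Xia [PX], and the use of traces of simple curves from Goldman and Xia [GX]. Those works study a given smooth measure, whereas ours is unknown and could be singular.

Section 4 lets $n$ tend to infinity. The heat kernel then appears through the mechanism of Lévy's zero-one law [L1, Chapter 4]: characters of a semi-simple group have no linear term. The difficulty is that partition functions might tend to zero, and we exclude this by a Harnack-type estimate. Section 5 completes the proofs.

## 1. Yang–Mills measures with vortices

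In this section we construct the measures which appear in the classification. We take $G=A\times S$, where $S=S_1\times\dots\times S_r$ has simple, simply connected factors.

### 1.1 Notations

A *graph* is a connected finite union of smooth embedded arcs which meet only at their ends and which, near each vertex, are straight rays in some chart. Piecewise geodesic graphs and their images by diffeomorphisms qualify. The faces are the components of the complement, and the graph is *cellular* if they are discs.

Let $p^j_t$ be the heat kernel measure of $\frac12\Delta$ on $S_j$, with $p_0^j=\delta_1$. Let $\omega(C)$ be the invariant probability on a conjugacy class $C$. If $\alpha$ is an irreducible representation of $S_j$, with dimension $d_\alpha$ and Casimir number $c_\alpha$, then

$$\frac{\chi_\alpha(x)}{d_\alpha}=1-\frac{c_\alpha|x|^2}{2\dim S_j}+O(|x|^3).\tag{1}$$

Indeed, the linear term vanishes by semi-simplicity, and the quadratic term is invariant, hence proportional to the metric.

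**Lemma 1.1.** *Let $t\ge0$, and let $(C_i)$ be classes in $S_j$ with $\sum|C_i|^2<\infty$. The convolution $q=p_t^j*\omega(C_1)*\omega(C_2)*\cdots$ converges, and*
$$\int|x|^2\,dq\le \mathrm{const}\,\Big(t+\sum|C_i|^2\Big).$$
*If $t>0$, or if at least $2\dim S_j$ of the classes are non-central, then $q$ has a continuous density with absolutely convergent Fourier series.*

*Proof.* The normalized Fourier coefficients are $e^{-c_\alpha t/2}\prod_i\chi_\alpha(C_i)/d_\alpha$, and these products converge by (1). Summing over the constituents of a faithful representation, we have $|x|^2\le\mathrm{const}\sum_\alpha(1-\mathrm{Re}\,\chi_\alpha(x)/d_\alpha)$. The bound follows from the inequality $|1-\prod z_i|\le\sum|1-z_i|$, valid for $|z_i|\le1$.

Hare [Ha] proved that $\omega(C)^{*k}\in L^2$ if $C$ is non-central and $k>\frac12\dim S_j$. By Hölder's inequality on the Fourier side, a convolution of any $\dim S_j$ non-central classes is in $L^2$. The convolution of two $L^2$ functions has an absolutely convergent Fourier series. ∎

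### 1.2 Definition of the measures

Let $\mathfrak a$ be the Lie algebra of $A$. Fix a Borel section $\mathrm{Log}:A\to\mathfrak a$ of $\exp$, of minimal norm. A *parameter* $\theta$ consists of:

- numbers $T_1,\dots,T_r\ge0$ and a covariance $Q$ on $\mathfrak a$;
- an element $b\in\mathfrak a$ with $\exp b=1$;
- a finite or countable multiset of classes $C_i\neq\{1\}$ of $G$, the *vortices*, with $\sum|C_i|^2<\infty$.

Write $C_i^j$ for the component of $C_i$ in $S_j$, and $\beta_i$ for the $\mathrm{Log}$ of its component in $A$. Let $z_i$ be independent points of law $\sigma$, and let $W_0$ be an independent $\mathfrak a$-valued white noise of covariance $Q$. For $F\subset M$ set

$$q_F=\bigotimes_j\Big(p^j_{T_j\sigma(F)}*\underset{z_i\in F}{\ast}\,\omega(C_i^j)\Big),\tag{2}$$

$$W(F)=b\,\sigma(F)+W_0(F)-\sigma(F)W_0(M)+\sum_i\beta_i\big(\mathbf 1_{z_i\in F}-\sigma(F)\big).\tag{3}$$

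We identify $q_F$ with its density when it has one. A parameter is required to satisfy three conditions.

**(i)** For each $j$, either $T_j>0$ or infinitely many $C_i^j$ are non-trivial.

**(ii)** The number $Z_\theta=\int_{S^{2g}}q_M([a_1,a_2]\cdots[a_{2g-1},a_{2g}])\,da$ is positive.

**(iii)** If $\chi$ is the differential of a non-trivial character of $A$, then $Q(\chi)>0$, or infinitely many $\chi(\beta_i)$ are non-zero, or $\chi(b)\ne\sum\chi(\beta_i)$.

All three hold if every $T_j$ is positive and $Q$ is non-degenerate. By (i) and Lemma 1.1, $q_F$ almost surely has a continuous density when $\sigma(F)>0$.

Let $\Gamma$ be a cellular graph. Given the $z_i$ and $W_0$, choose the two components of the edge variables independently, as follows. The $S$-component has law

$$Z_\theta^{-1}\prod_F q_F(h_{\partial F})\,dh.\tag{4}$$

The $A$-component is uniform among the configurations such that $h_{\partial F}=\exp W(F)$ for all $F$. Call $P_\theta^\Gamma$ the resulting unconditional law.

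**Proposition 1.2.** *There is a holonomy field whose distribution on each cellular graph $\Gamma$ is $P_\theta^\Gamma$. Its law $\mu_\theta$ is invariant and full.*

*Proof.* We follow Lévy's construction. For disjoint sets, $q_F*q_{F'}=q_{F\cup F'}$ and $W$ is additive. Hence the $P^\Gamma_\theta$ are probabilities compatible with subdivision, by the computation of [L1, §1.6]. They define $H$ on the piecewise geodesic paths of a metric with area form $\sigma$.

Let a simple loop $l$ bound a disc $D$ of area $s\le\frac12$. For each $j$ with $T_j=0$, fix $2\dim S_j$ vortices which are non-central in $S_j$. With probability $1-O(s)$ none of them lies in $D$, and then $q_{M\setminus D}$ is bounded by a constant. In that case the $S$-component of $H_l$ has conditional law at most $\mathrm{const}\cdot q_D$. Since also $E|W(D)|^2=O(s)$, Lemma 1.1 gives $E|H_l|\le\mathrm{const}\sqrt s$. By [L3, Theorem 3.3.1], a multiplicative function on piecewise geodesic paths with this bound extends to all paths, multiplicatively and continuously for convergence with fixed end points.

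The measure $P^\Gamma_\theta$ depends only on the oriented combinatorial structure of $\Gamma$ and on the areas of its faces. It is continuous in these areas: represent the faces by intervals of $[0,1]$ and use dominated convergence of the Fourier series. Every graph is a limit of piecewise geodesic graphs with the same structure and converging areas [L1, §2.7]. So the formula holds on all cellular graphs, and invariance follows.

In any disc, the $S$-components of the holonomies of finitely many lassos around disjoint small triangles have an absolutely continuous joint law. If there are enough lassos, they generate a dense subgroup of $S$ [L1, §5.3]. For nested discs $D_t$, condition (iii) says that $t\mapsto\chi(W(D_t))$ has a Brownian part, infinitely many jumps, or a drift. It therefore does not stay in a lattice, and the $A$-components generate a dense subgroup of $A$. A closed subgroup which projects onto both $A$ and $S$ contains $S$, by taking commutators, and so equals $G$. ∎

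## 2. From invariance to braids

Here $G$ is any compact connected group and $H$ is an invariant field. We reduce its study to that of a process indexed by $[0,1]$.

We write $\mathrm{Diff}_0$ for the group of diffeomorphisms isotopic to the identity. For a real representation $\alpha$, let $\mathcal A_\alpha$ be the linear span of $\alpha(G)$. Closed subgroups of $G$ are real algebraic, so two of them coincide if they have the same span in every representation.

### 2.1 Dependence on the areas

**Lemma 2.1.** *Let $\Gamma$ be a graph. If $\psi_0,\psi_1\in\mathrm{Diff}_0$ satisfy $\sigma(\psi_0F)=\sigma(\psi_1F)$ for each face $F$, then some area-preserving $\varphi\in\mathrm{Diff}_0$ sends $\psi_0(e)$ to $\psi_1(e)$ for each edge $e$.*

*Proof.* This is Moser's argument, as adapted in [L1, §2.2]. Set $\sigma_i=\psi_i^*\sigma$ and choose $\eta$ with $d\eta=\sigma_1-\sigma_0$. The periods of $\eta$ vanish on the boundaries of the faces, which span the kernel of $H_1(\Gamma)\to H_1(M)$. After subtracting a closed form, all its periods on $\Gamma$ vanish. Thus $\eta=du$ along the edges, for a function $u$ on $\Gamma$.

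Near a vertex, the radial homotopy formula gives $\eta=\eta'+df$, where $\eta'$ vanishes at the vertex and on radial vectors. So $u-f$ is constant on $\Gamma$ near the vertex. We may therefore extend $u$ smoothly to $M$, with $u-f$ constant near each vertex. Replacing $\eta$ by $\eta-du$, we obtain a primitive which vanishes at the vertices and along the edges.

Define $v_s$ by $\iota_{v_s}((1-s)\sigma_0+s\sigma_1)=-\eta$. This field vanishes at the vertices and is tangent to the edges. Its time-one map $\phi$ satisfies $\phi^*\sigma_1=\sigma_0$. Take $\varphi=\psi_1\phi\psi_0^{-1}$. ∎

Let $t=(t_F)$ be a positive probability vector. By Moser's theorem there is $\psi\in\mathrm{Diff}_0$ with $\sigma(\psi F)=t_F$. By the lemma, the law $\nu_{\Gamma,t}$ of $H\circ\psi$ on $\mathrm{Hom}(\pi_1\Gamma,G)/G$ does not depend on $\psi$. These laws are compatible with restriction to subgraphs and with transport by $\mathrm{Diff}_0$. They have two further properties.

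**(a)** *The law $\nu_{\Gamma,t}$ is continuous in $t$.* Locally, $\psi$ can be chosen to depend smoothly on $t$. Join the moving base point to a fixed one by a short geodesic, and use the continuity of $H$.

**(b)** *If $F$ is a face of a triangulation, its holonomy tends to $1$ in probability as $t_F\to0$.* By the lemma applied to the graph $\partial F$, the law of its class depends only on $t_F$. We can then shrink $F$ by homotheties in a chart.

### 2.2 The braided process

Fix a closed disc $D_0\simeq[0,1]\times[-1,1]$ in $M$, with a base point on its boundary. Let $P_n$ be the set of points $((i-\frac12)/n,0)$, $1\le i\le n$. The group $\pi_n=\pi_1(M\setminus P_n)$ is generated by simple loops $a_1,\dots,a_{2g}$ outside $D_0$ and the standard lassos $x_1,\dots,x_n$, with the relation

$$\Phi:=[a_1,a_2]\cdots[a_{2g-1},a_{2g}]\,x_1\cdots x_n=1.$$

We identify $R_n(G)=\mathrm{Hom}(\pi_n,G)$ with the set of tuples $(a,x)$ satisfying this relation. For a set of indices $J$, let $x_J$ be the product of the $x_i$, $i\in J$, in increasing order. Let $\mathcal B_n$ be the group of automorphisms of $\pi_n$ induced by the elements of $\mathrm{Diff}_0$ which preserve $P_n$.

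**Definition 2.2.** A *braided process* is a random element $a\in G^{2g}$ together with a process $(X_t)_{t\in[0,1]}$, continuous in probability and with $X_0=1$, which has the following property. Write $x_{[s,t]}=X_s^{-1}X_t$. For each $n$, the tuple $(a,x_1,\dots,x_n)$ with $x_i=x_{[(i-1)/n,\,i/n]}$ lies in $R_n(G)$, and its law $\lambda_n$ is invariant under conjugation and under $\mathcal B_n$.

The process is *full* if, for each $s>0$, the $X_t$ with $t\le s$ rational almost surely generate a dense subgroup.

We shall use two consequences of the definition.

**(P1)** The joint law of the increments over successive non-overlapping intervals depends only on their lengths.

**(P2)** Cut $[0,1]$ into $k$ equal cells, and consider in each cell the family of all increments, up to simultaneous conjugation. These $k$ families are exchangeable.

For (P1), the braid $(x_i,x_{i+1})\mapsto(x_{i+1},x_{i+1}^{-1}x_ix_{i+1})$ moves an increment to the left without changing it. This proves the claim at rational times, and continuity gives the rest. For (P2), braiding two adjacent cells exchanges them and conjugates one by the total increment of the other.

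**Proposition 2.3.** *There is a braided process such that, for every cellular graph $\Gamma$ with one point of $P_n$ in each face, $\lambda_n$ projects to $\nu_{\Gamma,(1/n,\dots,1/n)}$ through the isomorphism $\pi_1\Gamma\simeq\pi_n$. Its law determines the law of $H$. If $H$ is full, so is the process.*

*Proof.* We first show that the law induced on $R_n(G)/G$ does not depend on $\Gamma$. Put two such graphs in general position, and refine their union into a triangulation $\Gamma'$ avoiding $P_n$. Let the areas of the $n$ faces of $\Gamma'$ containing a puncture tend to $1/n$, and the others to $0$. By (b), any limit of the laws $\nu_{\Gamma',t}$ gives trivial holonomy to the unpunctured faces. It is thus a law on $R_n(G)/G$. By (a), it agrees with the laws coming from both graphs.

Let $\lambda_n$ be the conjugation-invariant lift of this law. Comparing $\Gamma$ with its image by a diffeomorphism shows that $\lambda_n$ is $\mathcal B_n$-invariant. Cutting each face into $k$ pieces shows that $\lambda_n$ is the image of $\lambda_{nk}$ under multiplication of consecutive groups of $k$ lassos. This defines $(a,X)$ at rational times.

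The class of $X_s$ has the law of the holonomy of a triangle of area $s$. By (b) and the rational case of (P1), $X$ is uniformly continuous in probability, so it extends to $[0,1]$.

If $\Gamma$ is cellular and $t$ is rational, then $\nu_{\Gamma,t}$ is obtained from some $\lambda_n$ by cutting the faces into pieces of area $1/n$. By (a), all the $\nu_{\Gamma,t}$ are determined. Since piecewise geodesic loops are dense, so is the law of $H$.

Suppose that $H$ is full. Fix $\alpha$, $\varepsilon>0$ and a geodesic triangle $D$ of area less than $s$. There are finitely many piecewise geodesic loops in $D$ whose holonomies span $\mathcal A_\alpha$ with probability greater than $1-\varepsilon$. Include them, with $\partial D$, in a cellular graph. Spanning is an open condition, so by (a) we may perturb the areas to rational values. Cutting the faces into equal pieces, we find $n$ and $k\le sn$ such that $x_1,\dots,x_k$ generate the algebra $\mathcal A_\alpha$ with probability greater than $1-\varepsilon$. ∎

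For $\mu_\theta$, the process is described as follows. Use (2) and (3) with $M$ replaced by $[0,1]$, and let $I_i$ be the $i$-th cell of length $1/n$. Given the $z_i$ and $W_0$, the $S$-component has law

$$Z_\theta^{-1}\prod_iq_{I_i}(x_i)\times\big(\text{Haar measure on }R_n(S)\simeq S^{2g+n-1}\big).\tag{5}$$

The Abelian increments are $\exp W(I_i)$, and the Abelian component of $a$ is independent and uniform.

### 2.3 The local holonomy group

**Proposition 2.4.** *If $c$ is a path from $m$ to $m'$, then $K_m=H_cK_{m'}H_c^{-1}$ almost surely. In particular, $K_m$ is normal in $\mathrm{Hol}_m(M)$. If $K_m=\{1\}$ almost surely, the field is of finite type.*

*Proof.* We may assume that $c$ is an embedded arc. Fix $\alpha$. For a smooth disc $D$, let $d(D)$ be the dimension of the span of $\alpha(\mathrm{Hol}(D))$; it does not depend on the base point. By Lemma 2.1, $E\,d(D)$ depends only on $\sigma(D)$. Taking balls, we see that its limit $d_0$ as $\sigma(D)\to0$ is the expected dimension of the span of $\alpha(K_m)$, for every $m$.

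Let $D$ be a thin disc containing $c$. The span of $\alpha(\mathrm{Hol}_m(D))$ contains those of $\alpha(K_m)$ and $\alpha(H_cK_{m'}H_c^{-1})$. It differs from each with probability at most $E\,d(D)-d_0$. Letting $\sigma(D)\to0$ proves the first assertion.

Suppose that $K_m$ is trivial, and let $N_n$ count the $x_i\neq1$. Given $\varepsilon$, choose a disc, of area $s$, whose holonomy group is trivial with probability at least $1-\varepsilon$. Placing $k=\lfloor sn/2\rfloor$ faces inside it gives $P(x_1=\dots=x_k=1)\ge1-\varepsilon$. By (P2),
$$P(N_n\ge p)\,\big(1-(1-k/n)^p\big)\le\varepsilon,$$
so $(N_n)$ is tight. ∎

### 2.4 Regularity and lifting

From now on, limits in $n$ are taken along the factorials.

**Lemma 2.5.** *A braided process has a càdlàg version.*

*Proof.* The argument is a variant of those used for contractable processes in [Ka]. Regard $G$ as a group of unitary matrices, and set $\mathcal F_t=\sigma(X_u,u\le t)$. For $h\le\frac14$ and $t\le\frac34$, (P1) gives

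$$X^h_t:=\frac1hE\Big[\int_t^{t+h}X_u\,du\,\Big|\,\mathcal F_t\Big]=X_t\,E[w_h\,|\,\mathcal F_t],\qquad w_h=\frac1h\int_0^hx_{[1-u,1]}\,du.$$

The real and imaginary parts of the entries of $X^h_t$ become submartingales after adding $2t/h$. So $X^h$ has one-sided limits along the rationals. By Doob's inequality, the supremum of $\|X^h_t-X_t\|$ over rational $t$ tends to $0$ in probability as $h\to0$. Hence $X$ has one-sided limits along the rationals of $[0,\frac34]$.

The process $X_1^{-1}X_{1-t}$ also satisfies (P1), which takes care of $[\frac14,1]$. Continuity in probability shows that the right limits form a version of $X$. ∎

We use this version, and write $\Delta_t=X_{t-}^{-1}X_t$. Almost surely no jump occurs at a rational time.

**Lemma 2.6.** *Let $\widetilde G\to G$ be a finite connected cover. Every full braided process in $G$ is, in law, the image of a full braided process in $\widetilde G$.*

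*Proof.* Let $\Pi$ be the kernel. Given $(a,x)$ of law $\lambda_n$, lift each $a_j$ uniformly and choose a uniform index $i$. Lift each $x_j$, $j\ne i$, uniformly among its lifts of minimal norm, and define the lift of $x_i$ by the relation. A given lift $\tilde\rho\in R_n(\widetilde G)$ has conditional probability
$$|\Pi|^{-2g}\,\frac1n\sum_i\prod_{j\ne i}w(\tilde\rho(x_j)),$$
where $w$ is a class function. The lifted law is therefore invariant under conjugation and under $\mathcal B_n$.

Multiplying consecutive increments gives a law on $R_k(\widetilde G)$ for each $k$ dividing $n$. It is $\mathcal B_k$-invariant, because each strand of a braid can be replaced by $n/k$ parallel strands. Pass to a subsequence along which these laws converge for every $k$. This defines a process $\widetilde X$ at rational times, whose image has the law of $X$.

For small $\varepsilon$, the construction gives
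$$P(|\widetilde X_s|>\varepsilon)\le s+P\big(\sup_{t\le s}|X_t|>\varepsilon\big).$$
By Lemma 2.5 and (P1), $\widetilde X$ extends to a braided process. It is full because a closed subgroup of $\widetilde G$ which maps onto $G$ has full dimension. ∎

## 3. The conditional law at a fixed scale

In this section and the next, $(a,X)$ is a full braided process in $G=A\times S$. Our goal is the following result.

**Theorem 3.1.** *The law of $(a,X)$ is a mixture of the laws of the braided processes of the measures $\mu_\theta$.*

The first step is to compute the law of the holonomy given the conjugacy classes of $n$ increments.

### 3.1 From Dehn twists to flows

A *block* is an interval of indices.

**Lemma 3.2.** *Let $g_1,\dots,g_n\in\alpha(G)$ and $d=\dim\mathcal A_\alpha$. Suppose that there are $d$ disjoint blocks, each of which generates the algebra $\mathcal A_\alpha$. Then the ordered products $g_J$ span $\mathcal A_\alpha$. If $\ell$ is a non-zero linear form on $\mathcal A_\alpha$ and $J$ is a uniform random subset, then $P(\ell(g_J)\ne0)\ge2^{-d}$.*

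*Proof.* Consider the span of the $g_J$ with $J$ contained in the first $k$ blocks. If the next block does not enlarge it, it is a right ideal containing $1$. This proves the first assertion.

For the second, we show by induction on $n$ that if $\ell$ is non-zero on $U=\mathrm{span}(g_J)$, then the probability is at least $2^{1-\dim U}$. Write $U=U'+g_1U'$, where $U'$ is the span obtained without the index $1$. If $U=U'$, both $\ell$ and $\ell(g_1\,\cdot)$ are non-zero on $U'$. Otherwise at least one of them is, and $\dim U'<\dim U$. The bound follows in each case. ∎

**Lemma 3.3.** *For a dense set of $s\in(0,1)$, the closed group generated by $X_s$ is almost surely a maximal torus.*

*Proof.* For a non-trivial character $\chi$ of a maximal torus, the product of $|\chi\circ w-1|^2$ over the Weyl group extends to a non-zero class function $f=\ell\circ\alpha$, for some representation $\alpha$ and linear form $\ell$. An element at which none of these countably many functions vanishes generates a maximal torus.

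The function $p(s)=P(f(X_s)=0)$ is upper semicontinuous, so its continuity points form a residual set. It suffices to show that $p(s)=0$ at such a point. As $u\downarrow0$,

$$P\big(f(X_s)=0\neq f(X_{s+u})\big)=p(s)-p(s+u)+P\big(f(X_s)\neq0=f(X_{s+u})\big)\longrightarrow0.\tag{6}$$

Fix a small rational $\varepsilon$, and let $x_1,\dots,x_n$ be the increments over $n$ equal cells of $[s,s+\varepsilon]$. By fullness and (P1), they satisfy the hypothesis of Lemma 3.2 with probability tending to $1$. For an independent uniform subset $J$, this gives
$$\liminf_nP\big(f(X_s)=0\ne f(X_sx_J)\big)\ge2^{-d}p(s).$$
Given $J$, the pair $(X_s,X_sx_J)$ has the law of $(X_s,X_{s+\varepsilon|J|/n})$, by (P1). Letting $\varepsilon\to0$ and using (6), we get $p(s)=0$. ∎

Let $\mathfrak s$ be the Lie algebra of $S$. Define $Y:G\to\mathfrak s$ by
$$\langle Y(x),v\rangle=\mathrm{tr}(\mathrm{ad}\,v\;\mathrm{Ad}\,x).$$
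This map is equivariant, so $Y(x)$ is fixed by the centralizer of $x$. For $1\le k<n$, the *twist flow* of the curve $x_1\cdots x_k$ acts on $R_n(G)$ as follows. At time $u$, it conjugates $x_1,\dots,x_k$ by $\exp(uY(x_1\cdots x_k))$ and fixes the other generators.

A *disc curve* is a simple closed curve which bounds a disc of $M$ containing $k$ punctures, with $1\le k<n$. It is the image of $x_1\cdots x_k$ by an element of $\mathcal B_n$, and we define its twist flow by transport. These flows change neither the Abelian components nor the classes of the $x_i$.

**Proposition 3.4.** *The measure $\lambda_n$ is invariant under the twist flow of every disc curve.*

*Proof.* If $h$ commutes with $X_s$, let $\Theta^s_h$ replace $X_t$ by $hX_th^{-1}$ for $t\le s$ and leave everything else unchanged. With $h=X_s$ and $s$ rational, this is a Dehn twist at every sufficiently fine scale, so it preserves the law of $(a,X)$. By continuity in probability, the same holds for every $s$.

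Conditionally on $X_s$, the law is therefore invariant under $\Theta^s_h$ for all $h$ in the closed group generated by $X_s$. When this group is a maximal torus, it contains $\exp(uY(X_s))$. Thus $\Theta^s_{\exp(uY(X_s))}$ preserves the law for a dense set of $s$, and by continuity for all $s$. Take $s=k/n$ and use the invariance under $\mathcal B_n$. ∎

### 3.2 Liouville measures

Until the end of Section 4, the letters $a,x,X$ denote $S$-components, and the Abelian components are written $\bar a,\bar x,\bar X$.

Let $O_n\subset S^{2g+n}$ be the open set of tuples with finite centralizer. For $y\in S^n$, let $\mathcal M_y$ be the product of $S^{2g}$ and the classes of $y_1,\dots,y_n$, with its natural probability measure. The corank of $\Phi:\mathcal M_y\to S$ at a point is the dimension of its centralizer. Hence
$$\mathcal N_y=\mathcal M_y\cap O_n\cap\{\Phi=1\}$$
is a manifold. It carries a smooth positive measure $\kappa_y$: for $f\in C_c(O_n)$, let $\kappa_y(f)$ be the value at $1$ of the density of the image under $\Phi$ of $f$ times the measure of $\mathcal M_y$. These measures have four properties.

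**(K1)** For $f\in C_c(O_n)$, the number $\kappa_y(f)$ is continuous in $y$. This follows by parametrizing the classes by $h\mapsto hy_ih^{-1}$ and applying the submersion theorem with parameters.

**(K2)** The measure $\kappa_y$ is invariant under conjugation and under the twist flows. Indeed, $\int\kappa_y\,dy$ is the Haar measure of $R_n(S)$ restricted to $O_n$. It is preserved by the automorphisms of the free group $\pi_n$ and by the flow of $x_1\cdots x_k$. The flows preserve classes and centralizers, so they preserve $\kappa_y$ for almost every $y$. By (K1), they preserve every $\kappa_y$.

**(K3)** Cut $\{1,\dots,n\}$ into $k$ blocks, and let $\mathrm{m}:S^{2g+n}\to S^{2g+k}$ multiply the entries of each block. For $x\in S^n$, let $q_i$ be the convolution of the invariant measures of the classes in the $i$-th block. It follows from the definition that, for $f\in C_c(O_k)$,
$$\kappa_x(f\circ\mathrm m)=\kappa_q(f):=\int\kappa_y(f)\,q_1(dy_1)\cdots q_k(dy_k).$$

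**(K4)** The manifold $\mathcal N_y$ is connected or empty. The space $\mathcal M_y$ is a compact connected quasi-Hamiltonian space with moment map $\Phi$. Since $S$ is simply connected, the fibres of $\Phi$ are connected [AMM, Theorem 7.2]. Near $\Phi^{-1}(1)$ the structure is equivalent to a Hamiltonian one [AMM, §3], and a connected symplectic quotient has a unique open orbit-type stratum, which is connected and dense [SL, LW]. If $\mathcal N_y$ is not empty, it is open in the fibre and so meets the preimage of this stratum. It then contains that preimage as a dense connected subset.

### 3.3 Identification of the conditional law

Let $\mathcal C_n$ be the $\sigma$-algebra generated by $\bar a$, the $\bar x_i$ and the classes of the $x_i$, $i\le n$.

**Proposition 3.5.** *There are events $\Omega_n$ with $P(\Omega_n)\to1$ and $\mathcal C_n$-measurable variables $c_n\ge0$ such that, for every Borel function $f\ge0$,*
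$$E\big[f(a,x)\mathbf 1_{\Omega_n}\,\big|\,\mathcal C_n\big]=c_n\,\kappa_x(f).\tag{7}$$

The proof rests on the following lemma. Let $\mathcal A\subset\mathrm{End}(\mathfrak s)$ be the span of $\mathrm{Ad}(S)$. This algebra contains $\mathrm{ad}\,\mathfrak s$ and is stable under transposition. It is therefore semi-simple, and the trace form is non-degenerate on it.

**Lemma 3.6.** *Let $\rho\in\mathcal N_y$. Suppose that $\{1,\dots,n/2\}$ contains blocks $B_1<B_2<B_3$ such that, for each $i$, the elements $\mathrm{Ad}\,\rho(x_J)$ with $J\subset B_i$ span $\mathcal A$. Then $T_\rho\mathcal N_y$ is spanned by the generators of the twist flows and of conjugation.*

*Proof.* Let $\Sigma$ be $M$ with small open discs around the punctures removed, and take coefficients in the local system $\mathfrak s_\rho$. Modulo conjugation, $T_\rho\mathcal N_y$ is the image of $H^1(\Sigma,\partial\Sigma)\to H^1(\Sigma)$. Under the duality $H_1(\Sigma)\simeq H^1(\Sigma,\partial\Sigma)$, the generator of the twist flow of $\gamma$ is, up to sign, the image of the cycle $\gamma\otimes Y(\rho(\gamma))$ [Go1]. It suffices to show that these cycles span $H_1(\Sigma)$. So let $u$ be a cocycle which pairs to zero with all of them. We prove that $u$ is a coboundary.

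Set $\dot\rho(w)=\mathrm{ad}\,u(w)\,\mathrm{Ad}\,\rho(w)\in\mathcal A$. This map satisfies the Leibniz rule, and our assumption is that $\mathrm{tr}\,\dot\rho(\gamma)=0$ for each disc curve. This includes every $x_J$ with $|J|<n$.

For $i=1,2,3$, choose a basis of $\mathcal A$ among the $\mathrm{Ad}\,\rho(x_J)$, $J\subset B_i$, including $J=\emptyset$. Let $\delta_i$ be the linear map which sends each basis element to the corresponding $\dot\rho(x_J)$. Then $\delta_i(1)=0$ and, for all $e_1,e_2,e_3\in\mathcal A$,
$$\mathrm{tr}\big(\delta_1(e_1)e_2e_3+e_1\delta_2(e_2)e_3+e_1e_2\delta_3(e_3)\big)=0.$$
Setting one argument equal to $1$ shows that, for $i\ne j$, the adjoint of $\delta_i$ for the trace form is $-\delta_j$. Hence the three maps equal a single skew map $\delta$. The displayed identity now says that $\delta$ is a derivation.

Given an index $p$, choose $B_i$ not containing it. The curves $x_{J\cup\{p\}}$, $J\subset B_i$, give
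$$\mathrm{tr}\big(\dot\rho(x_p)e+\mathrm{Ad}\,\rho(x_p)\,\delta(e)\big)=0\qquad(e\in\mathcal A).$$
Thus $\dot\rho(x_p)=\delta(\mathrm{Ad}\,\rho(x_p))$. Since $\mathcal A$ is semi-simple, $\delta=[\zeta,\cdot\,]$ for some $\zeta\in\mathcal A$. Projecting $\zeta$ equivariantly onto $\mathrm{ad}\,\mathfrak s$, we find $v\in\mathfrak s$ with $u(x_p)=v-\mathrm{Ad}\,\rho(x_p)v$ for all $p$. After subtracting a coboundary, all the $u(x_p)$ vanish.

It remains to treat the handles. Join two discs enclosing $B_1$ and $B_2$ by a band which follows $w=a_j$ or $w=a_j^{-1}$, choosing the direction for which the band does not cross itself. Then $x_J\,w\,x_{J'}w^{-1}$ is a disc curve, or is trivial, for all $J\subset B_1$ and $J'\subset B_2$. This gives $\mathrm{tr}(e\,[\mathrm{ad}\,u(w),e'])=0$ for all $e,e'\in\mathcal A$. So $u(w)$ is central in $\mathfrak s$, and hence zero. ∎

*Proof of Proposition 3.5.* Set $d=\dim\mathcal A$, and cut $\{1,\dots,n/2\}$ into $3d+\dim S+1$ equal blocks. Let $U_n\subset O_n$ be the open set where at least $3d$ blocks generate $\mathcal A$. Call $x$ *good* if, in each block, the $x_i$ can be replaced by conjugates which generate $\mathcal A$. This condition is $\mathcal C_n$-measurable. Set
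$$\Omega_n=\{x\text{ is good and }(a,x)\in U_n\}.$$
By fullness, all the blocks generate $\mathcal A$ with probability tending to $1$. Hence $P(\Omega_n)\to1$.

Let $x$ be good. In each block, the non-generating tuples form a proper algebraic subset of a connected product of classes. Outside $U_n$, at least $\dim S+2$ blocks fail to generate. So $\mathcal M_x\setminus U_n$ has codimension at least $\dim S+2$ in $\mathcal M_x$, and $\mathcal N_x\setminus U_n$ has codimension at least $2$ in $\mathcal N_x$. By (K4), $\mathcal N_x\cap U_n$ is connected, and it carries $\kappa_x$.

By Proposition 3.4, the conditional law of $(a,x)$ given $\mathcal C_n$ is almost surely invariant under conjugation and all the twist flows. On $\mathcal N_x\cap U_n$, write it as a distribution times $\kappa_x$. By (K2), the generators of these flows annihilate this distribution. By Lemmas 3.2 and 3.6, they span the tangent space at each point. The distribution is therefore a constant $c_n$. We set $c_n=0$ when $x$ is not good or $\mathcal N_x$ is empty. ∎

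## 4. The small scale limit

We now let $n$ tend to infinity in (7). All intervals in this section have rational end points.

### 4.1 The limit environment

For an interval $I$ and large $n$, let $q^n_I$ be the convolution of the invariant measures of the classes of the $x_i$ whose cell lies in $I$. Let $V_n^j(I)=\sum|x_i^j|^2$, the sum being over the same cells.

Let $\Xi_n$ be the point measure on $[0,1]\times((G/\mathrm{Ad})\setminus\{1\})$ which records the times $i/n$ and the classes of the non-trivial increments $(\bar x_i,x_i)$. By Lemma 2.5, it converges vaguely, almost surely, to the measure $\Xi$ which records the times and classes of the jumps.

Let $\mathcal E_n$ consist of $\bar a$, the variables $\bar X_{\lfloor nt\rfloor/n}$ for rational $t$, the measure $\Xi_n$ and the numbers $V_n^j(I)\in[0,\infty]$. It is $\mathcal C_n$-measurable. Along a subsequence, and jointly with the process at rational times, it converges in law to some
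$$\mathcal E=(\bar a,\bar X,\Xi,V).$$
We work on a probability space carrying both the process and $\mathcal E$.

**Lemma 4.1.** *Almost surely, for each $j$, one of the following holds. Either $V^j(I)=\infty$ for all $I$, and we set $T_j=\infty$. Or there is $T_j\in[0,\infty)$ such that, for all $I$,*
$$V^j(I)=T_j|I|\dim S_j+\sum_{t\in I}|\Delta^j_t|^2.$$
*The measures $q_I^n$ converge, jointly with the other variables, to $q_I=\bigotimes_jq_I^j$. Here $q^j_I$ is the Haar measure if $T_j=\infty$. Otherwise it is the convolution of $p^j_{T_j|I|}$ with the invariant measures of the classes of the jumps $\Delta^j_t$, $t\in I$.*

*Proof.* For $\varepsilon\in(0,\infty]$, let $V^j_{n,\varepsilon}(I)$ be the sum restricted to the terms with $|x^j_i|\le\varepsilon$. By (P2), given the unordered classes, it is a sum sampled without replacement. Its conditional mean is $|I|\,V^j_{n,\varepsilon}([0,1])$, and its conditional variance is at most
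$$\min(\varepsilon,\mathrm{diam}\,S_j)^2\;V_n^j([0,1]).$$

With $\varepsilon=\infty$, Chebyshev's inequality gives the first alternative on the event $\{V^j([0,1])=\infty\}$. On the complement, and for all but countably many $\varepsilon$, the limit of $V^j_{n,\varepsilon}(I)$ is $V^j(I)$ minus the contribution of the jumps larger than $\varepsilon$. Letting $\varepsilon\to0$ gives the second alternative.

The Fourier coefficients of $q^n_I$ are products of terms $\chi_\alpha(x^j_i)/d_\alpha$. The finitely many terms with $|x^j_i|>\varepsilon$ converge to those of the jumps. By (1), the product of the others is
$$\exp\Big(-(1+O(\varepsilon))\,\frac{c_\alpha V^j_{n,\varepsilon}(I)}{2\dim S_j}\Big).$$
Let $n\to\infty$ in a Skorokhod representation, and then let $\varepsilon\to0$. ∎

Fix a partition of $[0,1]$ into $k$ intervals. Let $y=(y_1,\dots,y_k)$ be the corresponding increments, and let $q^n$ and $q$ be the corresponding families of measures. By (7) and (K3), for Borel $f\ge0$ on $O_k$,

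$$E\big[f(a,y)\mathbf 1_{\Omega_n}\,\big|\,\mathcal C_n\big]=c_n\,\kappa_{q^n}(f).\tag{8}$$

We have no bound on $c_n$, but we can eliminate it between two functions $f,f'\in C_c(O_k)$. Test the resulting identity against bounded continuous functions of $\mathcal E_n$ and use (K1). In the limit,

$$E[f(a,y)\,|\,\mathcal E]\;\kappa_q(f')=E[f'(a,y)\,|\,\mathcal E]\;\kappa_q(f).\tag{9}$$

This says nothing if $\kappa_q=0$. The next proposition excludes that possibility.

### 4.2 The support of the increments

**Proposition 4.2.** *Almost surely, $x_I\in\mathrm{Supp}\,q_I$ for every interval $I$.*

*Proof.* Supports multiply under convolution, so the property passes from adjacent intervals to their union. It suffices to treat $I\subset[0,\frac12]$, the other half being symmetric.

Let $z$ be the tuple of increments over $l$ equal cells of $[\frac12,1]$. Let $\mathcal K\subset S^l$ be a compact conjugation-invariant set of tuples with finite centralizer. By fullness, countably many events of the form $\{z\in\mathrm{int}\,\mathcal K\}$ cover almost all of the probability space. We work on one of them.

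*Step 1. There is $\delta>0$, depending only on $\mathcal K$, such that almost surely $d(x_I,\mathrm{Supp}\,q_I)\notin(0,\delta)$ for all $I\subset[0,\frac12]$.*

Cut $[0,\frac12]$ into three intervals of which $I$ is the second, the other two being possibly empty. Put $k=l+3$ and $y=(y_1,x_I,y_3,z)$. The set
$$\mathcal K'=\{(a,y)\in R_k(S):(y_4,\dots,y_k)\in\mathcal K\}$$
is compact in $O_k$. Choose $f\in C_c(O_k)$ with $0\le f\le1$ and $f=1$ on $\mathcal K'$.

The continuous function $\kappa_y(f)$ depends only on the classes of the $y_i$, and it is positive on the projection $\mathcal K''\subset S^k$ of $\mathcal K'$. So there are $\delta,m_0,m_1>0$ with the following properties. We have $\kappa_y(f)\le m_1$ everywhere. We have $\kappa_y(f)\ge m_0$ whenever, for some $w\in\mathcal K''$, each $y_i$ is within $3\delta$ of the class of $w_i$.

Fix $w\in\mathcal K''$. Let $B_i$ be the open $\delta$-neighbourhood of the class of $w_i$, and let $B'$ be the open $3\delta$-neighbourhood of the class of $w_2$. For an open conjugation-invariant set $U\subset S$, consider the event
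$$\mathcal G=\{z\in\mathrm{int}\,\mathcal K,\ \ y_i\in B_i\text{ for all }i,\ \ y_2\in U\}.$$
Equation (8) gives the two inequalities
$$P(\mathcal G\cap\Omega_n\,|\,\mathcal C_n)\le c_nm_1\,q^n_2(U)\prod_{i\ne2}q_i^n(B_i),\qquad 1\ge c_nm_0\,q_2^n(B')\prod_{i\ne2}q_i^n(B_i).$$
Together they yield a bound which no longer involves $c_n$:
$$P(\mathcal G\cap\Omega_n\,|\,\mathcal C_n)\;q_I^n(B')\le\frac{m_1}{m_0}\,q_I^n(U).$$

The conditions defining $\mathcal G$ are open, and so are the conditions $q(B')>\eta$ and $q(\overline U)<\eta'$ on a measure $q$. Passing to the limit,
$$P\big(\mathcal G,\ q_I(B')>\eta,\ q_I(\overline U)<\eta'\big)\le\frac{m_1\eta'}{m_0\eta}.$$
Let $\eta'\to0$ and then $\eta\to0$. The event $\{\mathcal G,\ q_I(B')>0,\ q_I(\overline U)=0\}$ is thus negligible.

Now let $w$ run over a countable dense subset of $\mathcal K''$, and $U$ over a countable base of invariant open sets. If $0<d(x_I,\mathrm{Supp}\,q_I)<\delta$, one of these negligible events occurs. This proves Step 1.

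*Step 2. On every sufficiently fine partition, $d(x_I,\mathrm{Supp}\,q_I)<\delta$ for each cell $I$.*

If $T_j>0$, then $q_I^j$ has full support. Suppose that $T_j=0$, and fix $\varepsilon>0$. Select finitely many jumps of $X^j$ so that the squared norms of the others have sum less than $\varepsilon^2$.

On a fine enough partition, each cell $I$ contains at most one selected jump. Call it $\Delta$, with $\Delta=1$ if there is none. Since $X$ is càdlàg, we may also assume that $x^j_I$ is within $2\varepsilon$ of $\Delta$. By Lemma 1.1, the support of $q_I^j$ contains a point within $\mathrm{const}\cdot\varepsilon$ of $\Delta$. Taking $\varepsilon$ small proves Step 2.

By the two steps, $x_I\in\mathrm{Supp}\,q_I$ for all the cells of any sufficiently fine partition, and hence for their unions. ∎

### 4.3 Proof of Theorem 3.1

**Existence of densities.** Suppose that $T_j=0$ and that $X^j$ has finitely many jumps in some interval. On a subinterval, all the measures $q^j$ are then $\delta_1$. By Proposition 4.2, $X^j$ is constant there, which contradicts fullness. So by Lemma 1.1, every $q_I$ has a continuous density.

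**The semi-simple component.** Consider the partition into $k\ge3$ equal cells $I_i$. The complement of $O_k$ in $R_k(S)$ is a proper algebraic subset. Therefore $\kappa_q$ is the measure with density $\prod_iq_{I_i}(y_i)$ with respect to the Haar measure of $R_k(S)$. These measures are compatible with the merging of cells, so their total mass $Z$ does not depend on $k$.

By fullness, almost surely $(a,y)\in O_k$ for all large factorials $k$. For such $k$, take $f\in C_c(O_k)$ non-negative and positive at $(a,y)$. By (K1), $\kappa_{y'}(f)>0$ for $y'$ near $y$. Proposition 4.2 then gives $\kappa_q(f)>0$. Hence $Z>0$ almost surely.

By (9), the conditional law of $(a,y)$ given $\mathcal E$, restricted to $O_k$, is a multiple of $\kappa_q$. Its total variation distance from $\kappa_q/Z$ is thus at most $P((a,y)\notin O_k\,|\,\mathcal E)$, which tends to $0$. Both families of measures are compatible with merging, so they coincide for every $k$. This is formula (5).

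In particular, on the event $\{T_j=\infty\}$, the variable $X^j_s$ is conditionally uniform for every rational $s\in(0,1)$. This contradicts continuity in probability at $0$. So all the $T_j$ are finite.

**The Abelian handles.** Pushing the $i$-th puncture around a suitable loop is an element of $\mathcal B_n$. It preserves the classes of all the increments, and multiplies any one chosen coordinate of $\bar a$ by $\bar x_i$. Composing such moves and passing to the limit, we see that the law of $\mathcal E$ is unchanged when one coordinate of $\bar a$ is multiplied by $\bar X_s$, with $s$ rational. These elements generate a dense subgroup of $A$. Hence $\bar a$ is uniform and independent of $(\bar X,\Xi,V)$.

**The rest of the environment.** Let $L$ be the càdlàg lift of $\bar X$ to $\mathfrak a$ which starts at $0$ and whose jumps are given by $\mathrm{Log}$. Choose a continuous class function $\phi_0:S\to\mathbf R^p$ which separates classes, and set $\phi(x)=|x|^2(1,\phi_0(x))$. Consider the process
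$$\Lambda_t=\Big(L_t,\ tT_1,\dots,tT_r,\ \sum_{u\le t}\phi(\Delta_u)\Big).$$
It is continuous in probability. By (P2), the restrictions to $k$ equal cells of $\Xi_n$, $V_n$ and the increments of $\bar X$ are exchangeable, and this passes to the limit. So $\Lambda$ has exchangeable increments.

Kallenberg's theorem [Ka, Chapter 2] states that such a vector-valued process on $[0,1]$ has the form
$$\Lambda_t=t\Lambda_1+\varsigma B_t+\sum_i\gamma_i(\mathbf 1_{\tau_i\le t}-t),\qquad\sum_i|\gamma_i|^2<\infty.$$
Here $B$ is a Brownian bridge, the $\tau_i$ are uniform, and $B$, the $\tau_i$ and the family of coefficients $(\Lambda_1,\varsigma,(\gamma_i))$ are independent.

The coefficients define a random $\theta$. The value $\Lambda_1$ gives the $T_j$ and $b=L_1$, with $\exp b=\bar X_1=1$. The matrix $\varsigma$ gives $Q$. The jumps $\gamma_i$ give the classes $C_i$, which are square-summable because $V$ is finite and $\sum|\gamma_i|^2<\infty$.

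Given $\theta$, the jump times are independent and uniform, the measures $q_I$ are those of (2), and $L_t=W([0,t])$ as in (3). Conditions (i) and (ii) were proved above. If (iii) failed, a non-trivial character would be trivial on $\bar X_t$ for all small $t$, contrary to fullness. Thus $\theta$ is a parameter, and given $\theta$ the process is that of $\mu_\theta$. ∎

## 5. Classification of the invariant fields

**Proof of Theorem B.** By Proposition 1.2, a mixture of images of the $\mu_\theta$ is a full invariant law. Conversely, let $H$ be full and invariant. Its braided process lifts to $A\times S$ by Lemma 2.6, and Theorem 3.1 applies to the lift. So $H$ has the same braided process as a mixture of images of the $\mu_\theta$. By Proposition 2.3, it has the same law.

Let $G=A\times S$. For uniqueness, we check that under $\mu_\theta$ the parameter can be read from the process. Given the $z_i$, formula (5) shows that on each half of $[0,1]$ the $S$-component has a bounded density with respect to the process with independent increments of laws $q_I$.

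For the latter process, write each of the increments of length $1/n$ as a product of three independent factors: a Brownian increment, the contribution of the first $p$ vortices, and that of the others. By Lemma 1.1, the squared norms of the third factors have total expectation at most $\mathrm{const}\sum_{i>p}|C_i|^2$. Let $n\to\infty$ and then $p\to\infty$. We find that the jumps of the process are exactly the classes $C_i$ at the times $z_i$, and that
$$V^j_n([0,1])\longrightarrow T_j\dim S_j+\sum_i|C^j_i|^2\quad\text{in probability.}$$
Finally, $b=L_1$, and $Q$ is the continuous quadratic variation of $L$. Hence the law of a mixture determines the mixing measure.

If $\mu_\theta$ is a proper convex combination of two invariant laws, both are full, hence both are mixtures. By uniqueness, both equal $\mu_\theta$. Conversely, uniqueness shows that a mixture with a non-Dirac mixing measure is not extreme. ∎

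**Proof of Theorem C.** On the event $\{\mathrm{Hol}_m(M)=G\}$, Proposition 2.4 shows that $K_m$ is a normal subgroup $K$ independent of $m$. This event, and the group $K$ on it, are almost surely unchanged when $H$ is replaced by $H\circ\varphi$. Conditioning on them therefore preserves invariance, and by ergodicity they are deterministic.

If the event has probability zero, we are in the first case. If $K\ne G$, the image of the field in $G/K$ has trivial local holonomy group, so it is of finite type by Proposition 2.4. If $K=G$, Theorem B and extremality give the third case. ∎

**Proof of Theorem A.** The normal subgroup $K$ is either $G$ or contained in the finite centre $Z(G)$. As above, we may condition on each of these two events. The absence of vortices means that $\max_i|x_i|\to0$ in probability, so that $X$ has no jumps.

Suppose that $K\subset Z(G)$. By Proposition 2.4 applied in $G/Z(G)$, the number $N_n$ of non-central increments is tight. With probability tending to $1$, the central increments all equal $1$, and then $|X_{k/n}|\le N_n\max_i|x_i|$ for all $k$. Hence $X\equiv1$. Under $\nu_{\Gamma,t}$, every face of a cellular graph thus has trivial holonomy, first for rational $t$ and then for all $t$ by continuity. The field is flat.

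Suppose that $K=G$, and write $G=S/\Pi$. By Theorem B, the law is a mixture of images of measures $\mu_\theta$. Since $X$ has no jumps, all their vortices lie in $\Pi$. There are then finitely many of them, and (i) gives $T>0$.

Each $q_F$ is therefore the heat kernel $p_{T\sigma(F)}$ translated by an element of $\Pi$. Multiplying edge variables by elements of $\Pi$ does not change their image in $G$, and allows us to gather all these translations in one face. Formula (4) becomes the discrete Yang–Mills measure with coupling constant $T$, on the bundle determined by the product of the vortices in $\Pi\simeq\pi_1(G)$ [Se, L2]. ∎
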